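\documentclass{article}
\title{Knots you can tie in a Lagrangian surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{parskip}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\rp}{\mathbf{RP}^2}
\newcommand{\ain}{a_{\mathrm{in}}}
\newcommand{\aout}{a_{\mathrm{out}}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\theoremstyle{definition}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}
\maketitle

\begin{abstract}
Every Lagrangian torus in \(\RR^4\) is unknotted. What about nonorientable Lagrangians? We show that a nonorientable ribbon surface is isotopic to a Lagrangian if and only if its normal Euler number and Euler characteristic satisfy \(e=-\chi>0\). In particular, a closed nonorientable surface with one Lagrangian embedding in \(\RR^4\) has infinitely many smoothly distinct ones. We also determine all fundamental groups of complements of closed connected Lagrangians in \(\RR^4\). Finally, in any symplectic 4-manifold, we show that the Lagrangian and smooth isotopy classifications of surfaces with \(e=-\chi\) agree once the genus is allowed to grow by local surgeries.
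\end{abstract}

\section{Introduction}

The problem of Lagrangian knots \cite{Arnold,EP,PS} in a symplectic 4-manifold \((X,\omega)\) has two halves.

\begin{Question}[Realisation]\label{qun:exist}
Which smooth isotopy classes of closed surfaces in \(X\) contain a Lagrangian?
\end{Question}

\begin{Question}[Uniqueness]\label{qun:unique}
When are two smoothly isotopic Lagrangian surfaces isotopic through Lagrangians?
\end{Question}

The normal Euler number of a Lagrangian surface is \(e=-\chi\). Among orientable surfaces in \(\RR^4\) this leaves only tori, and all Lagrangian tori in \(\RR^4\) are Lagrangian isotopic \cite{DGI}. Much less is known about nonorientable surfaces. Evans \cite{Evans} asked how the answer to Question \ref{qun:exist} changes as \([\omega]\) varies, found a Klein bottle for which it does change, and raised the possibility that Lagrangians of high genus are flexible. Dimitroglou Rizell and Lawrence \cite{DRL} have since found knotted examples in \(\RR^4\), of large unspecified genus.

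We will see that flexibility in \(\RR^4\) begins at the smallest possible nonorientable genus. There are three results.
\begin{itemize}
\item Theorem \ref{thm:ribbon}, the main one, answers Question \ref{qun:exist} completely for ribbon surfaces in \(\RR^4\). Once tori and Klein bottles are set aside, \(e=-\chi\) is the only obstruction.
\item Theorem \ref{thm:groups} characterises the fundamental groups of complements of all closed connected Lagrangians in \(\RR^4\), ribbon or not.
\item Theorem \ref{thm:stable} answers both questions, for all surfaces in all symplectic 4-manifolds, up to a local stabilisation which raises the nonorientable genus by four.
\end{itemize}

Throughout, it helps to view a Lagrangian surface as a movie of immersed plane curves. A Lagrangian tube of embedded circles cannot be threaded through itself, because all of its circles enclose the same area. The main idea of the paper is that two small, steadily growing kinks remove this obstacle, however many times the tube has to pass through itself.

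\section{The knotting question}

\subsection{Review}

\begin{Definition}
Unless we say otherwise, surfaces are closed, connected and smoothly embedded, and \(X\) is oriented by \(\omega^2\). Write \(T\) for the unknotted torus in \(\RR^4\) and \(P_\pm\) for the unknotted projective planes with \(e=\pm2\). The {\em group} of a surface is the fundamental group of its complement, and \(m\) denotes a meridian. Since \(P_\pm\) has group \(\ZZ/2\), connected sum with \(P_\pm\) imposes the relation \(m^2=1\).
\end{Definition}

\begin{Remark}\label{rmk:known}
Here is what is known about Question \ref{qun:exist} in \(\RR^4\).
\begin{enumerate}
\item An orientable Lagrangian is an unknotted torus (Dimitroglou Rizell, Goodman and Ivrii \cite{DGI}).
\item The surface \(\#_k\rp\) has a Lagrangian embedding if and only if \(k\in\{6,10,14,\ldots\}\). The examples are Givental's \cite{Givental}, the congruence is in \cite{Audin}, and Shevchishin \cite{Shev} excluded the Klein bottle.
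\item For some large \(k\) there are several smoothly distinct Lagrangian embeddings \cite[Section 6]{DRL}. In a related result, Dimitroglou Rizell \cite{DR} approximates totally real concordances by Lagrangian ones after adding sufficiently many zigzags to their ends. The idea that zigzags permit knotting comes from these two papers. In both, the number of zigzags, or the genus, is allowed to depend on the knots being realised.
\end{enumerate}
\end{Remark}

An {\em arc} on a surface \(\Sigma\) is an embedded path which meets \(\Sigma\) exactly at its endpoints and is not tangent to it there. In dimension four, homotopic arcs are isotopic. A {\em 1-handle} is an embedded copy of \([0,1]\times D^2\) meeting \(\Sigma\) in the two end discs. To attach it is to replace these discs by \([0,1]\times\partial D^2\). This does not change \(e\).

\begin{Remark}\label{rmk:handles}
We use three standard facts about 1-handles \cite{Boyle,Kamada}.
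\begin{enumerate}
\item[(H1)] Up to isotopy, the result of attaching 1-handles (to a possibly disconnected surface) depends only on the homotopy classes of their core arcs and on how each handle matches the local orientations at its two feet.
\item[(H2)] If the surface is connected and has a summand \(P_\pm\) then the matching does not matter, since sliding a foot through the cross-cap reverses it.
\item[(H3)] The surface \(P_+\#P_-\) is an unknotted sphere with a 1-handle attached.
\end{enumerate}
\end{Remark}

\subsection{Surgery}

Near a transverse double point of a Lagrangian immersion there are Darboux coordinates \(z_j=x_j+iy_j\) in which the branches are
\[A=\RR\times e^{-i\pi/4}\RR,\qquad B=i\RR\times e^{i\pi/4}\RR.\]
Let \(\Gamma\subset\CC\) be the boundary of the first quadrant with its corner convexly rounded off. Polterovich surgery \cite{Polterovich} replaces \(A\cup B\) by
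\begin{equation}\label{eq:neck}
\{(\gamma\cos\varphi,\ e^{-i\pi/4}\gamma\sin\varphi)\ :\ \gamma\in\Gamma,\ \varphi\in\RR/2\pi\ZZ\}.
\end{equation}
A second version uses the second quadrant. There are complex coordinates \((\zeta_1,\zeta_2)\) in which \(\omega=\mathrm{Re}(d\zeta_1\wedge d\zeta_2)\), the branches are the axes, and the two versions are cut-offs of \(\zeta_1\zeta_2=\pm\epsilon\). These coordinates induce the symplectic orientation. Smoothly, then, both versions are the smoothing of a complex node. This operation makes sense for any transverse double point in an oriented 4-manifold, and we call it {\em resolution}. It lowers \(\chi\) by \(2\) and raises \(e\) by \(2\).

\begin{Remark}\label{rmk:movie}
Regard \(x_2\) as time, the \(z_1\)-plane as the plane of a link diagram, and \(y_2\) as height. Then \(A\cup B\) is the movie of a crossing change. On \eqref{eq:neck} the function \(x_2\) has two saddles, and the regular level \(x_2=0\) is \(\Gamma\cup-\Gamma\). So resolution replaces the crossing change by two band moves, passing through a smoothing of the crossing.

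In this model the height of \(A\) minus the height of \(B\) decreases through zero, and the smoothing cuts off the first and third quadrants. If the difference increases through zero instead, we rotate \(z_1\) by a right angle and find that the other two quadrants are cut off. The same description applies whenever the branches are products of lines on which \(x_2\) is nonconstant, after a linear symplectic change in each factor which preserves the level sets of \(x_2\).
\end{Remark}

\subsection{Tubing}

A {\em framing} of an arc on a Lagrangian \(L\) is a homotopy class of paths of Lagrangian planes along the arc, joining the tangent planes of \(L\) at its ends. Two framings differ by an integer, their relative Maslov index.

The symplectic normal bundle of the arc has rank two, and \(TL\) determines a line in it at each end. Choose a trivialisation taking these lines to the \(x_1\)-axis and the \(y_1\)-axis respectively. Up to homotopy and overall sign, this choice is the same as a framing. By the Darboux--Weinstein theorem it extends to a symplectic chart in which the arc is the segment \(0\leq y_2\leq1\) of the \(y_2\)-axis and \(L\) is
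\[\{y_1=y_2=0\}\cup\{x_1=0,\ y_2=1\}.\]
A {\em finger move} replaces the first sheet by the graph of the differential of \(\epsilon\,\beta(x_1/\delta)\,\psi(x_2/\epsilon)\). Here \(\beta\) is an even bump function equal to \(1\) near \(0\). The function \(\psi\) has compact support, \(-\delta\leq\psi'\leq1+\delta\), and \(\psi'\) takes the value \(1\) exactly twice, transversely. For \(\epsilon\ll\delta\ll1\) the move takes place close to the arc and creates two double points.

\begin{Definition}
A {\em tubing} of \(L\) along an arc is the result of a finger move followed by the surgery \eqref{eq:neck} at both double points. Using smooth oriented charts, we define {\em smooth tubings} of any surface in the same way.
\end{Definition}

The Darboux--Weinstein theorem holds with parameters. Hence an isotopy of pairs (Lagrangian, framed arc) induces a Lagrangian isotopy of tubings.

\begin{Lemma}\label{lma:tubing}
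Let \(\Sigma'\) be a tubing of \(\Sigma\) along an arc.
\begin{enumerate}
\item Up to smooth isotopy, \(\Sigma'\) is obtained from \(\Sigma\) by attaching a 1-handle along the arc and summing with two copies of \(P_+\).
\item In the Lagrangian case, \(\Sigma'\) contains an embedded loop which bounds a disc of Maslov index \(1\) whose interior misses \(\Sigma'\).
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Label the two crossings and their two smoothings by their slopes \(1,-1,0,\infty\) as rational tangles. The finger move changes a crossing and changes it back. By Remark \ref{rmk:movie} the two resolutions use different smoothings. So, up to symmetry, the tubing is the movie of band moves
\[1\to0\to-1\to\infty\to1.\]
If \(p,q,r\) form an unoriented skein triple, then the cobordism \(p\to q\to r\) is the connected sum of \(p\to r\) with an unknotted projective plane \cite[Lemma 7.2]{KM}. (Slide one band over the other: it becomes a half-twisted band on a single strand.) Apply this to \(0\to-1\to\infty\) and then to \(0\to\infty\to1\). We are left with two projective planes and the movie \(1\to0\to1\). This movie is a band followed by its dual, which is a 1-handle along the arc. Since \(e\) has increased by \(4\), both projective planes are \(P_+\).

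(2) After the finger move the two sheets cut out a bigon in the plane \(z_1=0\). The curves \(\varphi=\pm\pi/2\) in \eqref{eq:neck} round off its corners, giving a smooth disc which meets \(\Sigma'\) exactly in its boundary. Along the boundary, \(T\Sigma'\) is the sum of the tangent line, which contributes \(2\) to the Maslov index, and a line in the \(z_1\)-plane. The latter makes a clockwise quarter turn at each corner, so it contributes \(-1\).
\end{proof}

\section{Ribbon surfaces}

\subsection{Statement}

\begin{Definition}
A {\em ribbon surface} in \(\RR^4\) is a surface \(\Sigma_0\#pP_+\#qP_-\), where \(p,q\geq0\) and \(\Sigma_0\) is obtained from an unlink of 2-spheres by attaching 1-handles.
\end{Definition}

For orientable surfaces this is the usual notion. It includes all spun knots, and the group of any orientable surface in \(\RR^4\) is the group of a ribbon surface \cite{Kamada}.

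\begin{Theorem}\label{thm:ribbon}
A ribbon surface \(\Sigma\subset\RR^4\) is smoothly isotopic to a Lagrangian if and only if it is an unknotted torus or \(e(\Sigma)=-\chi(\Sigma)>0\).
\end{Theorem}

In particular, if \(\Sigma\) is any orientable ribbon surface of genus \(g\geq2\) then \(\Sigma\#(2g-2)P_+\) is isotopic to a Lagrangian. Its nonorientable genus is \(4g-2\). Take \(\Sigma\) to be a spun knot with \(g\) trivial handles. For two-bridge knots the groups below are dihedral, of order twice the determinant, so we obtain:

\begin{Corollary}
For every \(k\in\{6,10,14,\ldots\}\) and every knot \(K\subset S^3\) there is a Lagrangian \(\#_k\rp\subset\RR^4\) with group \(\pi_1(S^3\setminus K)/\langle\!\langle m^2\rangle\!\rangle\). In particular, for each such \(k\) there are infinitely many smooth isotopy classes of Lagrangians of nonorientable genus \(k\).
\end{Corollary}

\begin{Remark}
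The proof takes up the rest of this section. It uses Satoh's description \cite{Satoh} of a ribbon torus as a tube lying over an immersed plane curve, which passes through itself at some of the crossings. We first build a Lagrangian tube which can be made slightly thinner or fatter at will, and then thread it.
\end{Remark}

\subsection{A torus with two kinks}\label{sct:kinks}

Let \(S^1=\RR/\ZZ\) and \(Q=\CC\times T^*S^1\), with coordinates \((z,t,h)\) and symplectic form \(dx\wedge dy+dt\wedge dh\). The {\em shadow} of a surface at time \(t\) is the projection to \(\CC\) of its slice at that time.

Suppose the shadows of a Lagrangian have a crossing which cuts off an embedded loop of area \(a(t)\). If we traverse the loop anticlockwise then Stokes's theorem gives
\begin{equation}\label{eq:area}
a'(t)=h(\mbox{start of loop})-h(\mbox{end of loop}).
\end{equation}

Begin with the Lagrangian torus \(T_0=\{\pi|z|^2=1,\ h=0\}\). Put \(\theta=\arg(z)/2\pi\). The momenta \(1-\pi|z|^2\) and \(h\), conjugate to \(\theta\) and \(t\), identify a neighbourhood of \(T_0\) with a neighbourhood of the zero-section in \(T^*T_0\).

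Fix a closed interval \(J\subset S^1\). Let \(Z\subset T_0\) be a contractible embedded circle made of the two segments \(\{t\in J,\ \theta=0\}\) and \(\{t\in J,\ \theta=1/2\}\), joined by U-turns just beyond the ends of \(J\). Choose coordinates \((u,s)\) near \(Z\), with \(Z=\{u=0\}\), which agree up to constants with \((\theta,t)\) along one segment and with \((-\theta,-t)\) along the other. Let \(p,\sigma\) be the conjugate momenta.

Let \(\kappa\colon\RR\to\RR^2_{u,p}\) be an immersed curve with the following properties. It agrees with the \(u\)-axis outside a compact set, it satisfies \(\int_\kappa p\,du=0\), and it has a single transverse crossing, which cuts off a loop of area \(1\). We call such a loop a {\em kink}. Let \(G\) be the compactly supported function with \(dG=\frac12\kappa^*(p\,du-u\,dp)\).

Given a small positive Morse function \(a\) on \(Z\), replace the zero-section near \(Z\) by the immersion
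\[(v,s)\longmapsto(u,p,s,\sigma)=\Big(\sqrt{a(s)}\,\kappa(v),\ s,\ a'(s)G(v)\Big).\]
This pulls \(du\wedge dp\) back to \(-a'\,ds\wedge dG\) and \(ds\wedge d\sigma\) back to \(a'\,ds\wedge dG\), so we get an immersed Lagrangian torus \(T_a\subset Q\). The values of \(G\) at the two preimages of the crossing differ by \(\pm1\). Hence \(T_a\) has one double point for each critical point of \(a\), and no others. They are transverse because \(a\) is Morse.

For \(t\in J\), the shadow of \(T_a\) is a circle with two kinks. One lies inside the circle and one outside, because the two coordinate systems differ by a half turn (Figure \ref{fig:kinks}). Let \(\ain(t)\) and \(\aout(t)\) be their areas. These are the values of \(a\) on the two segments of \(Z\).

\begin{figure}[htb]
\begin{center}
\begin{tikzpicture}[scale=0.9]
\draw[thick,red] (1.3,0) .. controls (1.3,0.9) and (0.6,1.4) .. (0,1)
 .. controls (-1.5,0) and (1.5,0) .. (0,1)
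 .. controls (-0.6,1.4) and (-1.3,0.9) .. (-1.3,0)
 .. controls (-1.3,-0.7) and (-0.5,-0.6) .. (0,-1.1)
 .. controls (0.45,-1.55) and (-0.45,-1.55) .. (0,-1.1)
 .. controls (0.5,-0.6) and (1.3,-0.7) .. (1.3,0);
\begin{scope}[shift={(5,0)}]
\draw[thick,red] (1.5,0) .. controls (1.5,0.9) and (0.6,1.4) .. (0,1)
 .. controls (-0.6,0.6) and (0.6,0.6) .. (0,1)
 .. controls (-0.6,1.4) and (-1.5,0.9) .. (-1.5,0)
 .. controls (-1.5,-0.7) and (-0.5,-0.6) .. (0,-1.1)
 .. controls (1.2,-2.3) and (-1.2,-2.3) .. (0,-1.1)
 .. controls (0.5,-0.6) and (1.5,-0.7) .. (1.5,0);
\end{scope}
\end{tikzpicture}
\end{center}
\caption{Schematic shadows at a thin time (left) and a fat time (right).}
\label{fig:kinks}
\end{figure}

\begin{Definition}
A time \(t\in J\) is {\em thin} if \(\ain(t)>2\aout(t)\) and {\em fat} if \(\aout(t)>2\ain(t)\).
\end{Definition}

\begin{Lemma}\label{lma:thinfat}
At a thin time, the shadow lies in the interior of a smooth closed disc \(\Delta_t\) of area less than \(1\). At a fat time, the shadow misses a smooth closed disc \(\Delta_t\) of area \(1\) and winds once around it.
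\end{Lemma}
\begin{proof}
Deleting the kinks leaves an embedded circle with two corners. Let \(b\) be the area it encloses. The signed area of the shadow is \(1\), because \(\int_\kappa p\,du=0\). The inner kink runs anticlockwise and the outer kink clockwise, so \(b+\ain-\aout=1\).

The union of the shadow and its bounded complementary regions consists of two discs joined at a point. Its area is \(b+\aout=1-\ain+2\aout\). The region of winding number one is an open disc of area \(b-\ain=1-2\ain+\aout\).
\end{proof}

\begin{Lemma}\label{lma:choose}
Let \(t_1<\cdots<t_r<t_*\) be interior points of \(J\). We can choose \(a\) so that each \(t_j\) is thin or fat, as we prescribe, and so that \(a\) has only two critical points: a minimum in the U-turn before \(J\), and a maximum on the outer kink at time \(t_*\).
\end{Lemma}
\begin{proof}
For small \(\epsilon\), let \((\ain,\aout)(t_j)\) be \(100^j\epsilon\,(10,1)\) if \(t_j\) is to be thin and \(100^j\epsilon\,(1,10)\) if it is to be fat. Both coordinates increase strictly with \(j\). We can therefore interpolate so that \(a\) increases along both arcs of \(Z\) from the minimum to the maximum.
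\end{proof}

By a \(C^1\)-small Lagrangian perturbation, make each branch of \(T_a\) agree with its tangent plane near the two double points. We use the coordinates \((z,t,h)\) at the maximum and \((u,p,s,\sigma)\) at the minimum. Since \(a'=0\) there, the tangent planes are products of lines, and we can perform surgery as in Remark \ref{rmk:movie}. The result is an embedded Lagrangian \(W\subset Q\) with \(\chi(W)=-4\).

Place the corner of the kink in the first quadrant. Then \eqref{eq:area} says that \(a'\) is the height of \(A\) minus the height of \(B\). So at the maximum the smoothing detaches the kink, and at the minimum it does not.

It follows that for \(t\) in a short open interval \(I\) around \(t_*\), the shadow of \(W\) has two components, lying outside one another. One is a circle with an inner kink. The other is a small embedded circle, which we call the {\em bubble}. Let \(N\subset S^1\) be the union of three disjoint closed intervals: the closure of \(S^1\setminus J\), and two short intervals adjoining \(I\) which contain the remaining times affected by the surgery at the maximum. For \(t\notin N\), let \(K_t\subset\CC\) be the union of the shadow and the discs bounded by its kinks and bubble.

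\begin{Lemma}\label{lma:smoothW}
The surface \(W\) is smoothly isotopic to a surface \(W'\) of the following form.
\begin{enumerate}
\item \(W'\) is obtained from a torus \(\{z\in\partial D_t,\ h=0\}\), where \(D_t\) is a loop of embedded discs, by attaching a 1-handle and summing with two copies of \(P_+\).
\item Over \(I\), the handle lies in \(\{h=0\}\) and is swept out by the discs bounded by the bubbles. The rest of the handle and the copies of \(P_+\) lie over \(N\).
\end{enumerate}
Given finitely many times \(t\notin N\), we can arrange that near each of them the isotopy preserves time and keeps the shadow in any prescribed neighbourhood of \(K_t\).
\end{Lemma}
\begin{proof}
Read the part of \(W\) near \(Z\) as a movie with time \(s\) and height \(\sigma\). Away from the two surgeries, each frame is an arc with a kink whose strands cross at different heights. Remove these kinks by a family of first Reidemeister moves, performed over small neighbourhoods of the discs they bound. The diagrams are now embedded, so we can scale the height to zero. Away from the given times we also straighten the arcs.

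Near the maximum, a band move splits the kink off as an unknotted circle, which persists over \(I\) and is then rejoined. This is the movie of a 1-handle. Near the minimum there are two band moves between a kinked arc and a plain arc. Each is the standard movie of a connected sum with an unknotted projective plane. Both planes are \(P_+\), because \(e(W)=-\chi(W)=4\).
\end{proof}

\subsection{Threading}

Let \(\Sigma\) be an oriented ribbon surface of genus \(2\). Its spheres \(S_i\) bound disjoint oriented 3-balls, and their complement has free fundamental group on the meridians \(m_i\). The core of each handle determines a word in the \(m_i^{\pm1}\), which records its signed intersections with the balls. Any two systems of disjoint oriented 3-balls of the same size are isotopic. So, by (H1), \(\Sigma\) is determined by these words and by which spheres each handle joins.

Slide the feet of the handles over one another until the spheres are joined in a single cycle, with one handle left over. Insert a new small sphere \(S_0\) into one of the handles of the cycle, and slide both feet of the spare handle onto it. Now \(\Sigma\) is described by:
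\begin{itemize}
\item spheres \(S_0,\ldots,S_n\);
\item a handle from \(S_i\) to \(S_{i+1}\), with word \(w_i\), for each \(i\in\ZZ/(n+1)\);
\item a handle from \(S_0\) to itself, with word \(w_*\).
\end{itemize}
None of the words involves \(m_0\).

Choose consecutive intervals \(E_0,O_1,E_1,\ldots,O_n,E_n\) in the interior of \(J\), and a later interior time \(t_*\). Let \(O_0\) be the closure of the rest of \(S^1\). For each \(i\), mark one time inside \(E_i\) for each letter of \(w_i\), in order. For each occurrence of \(m_j^{\pm1}\) in any of the words \(w_0,\ldots,w_n,w_*\), mark its own {\em partner} time inside \(O_j\).

Use Lemma \ref{lma:choose} to construct \(W\) so that the marked times in the \(E_i\) are thin and the partner times are fat. We may assume \(N\cup I\subset O_0\). Then mark one time in \(I\) for each letter of \(w_*\), in order.

Next choose a generic immersion \(c\colon S^1\to\RR^2\) which, for each letter, has a crossing between the time of that letter and its partner. We may prescribe the sign of each of these crossings, and we require that no crossing involve a time in \(N\). To find \(c\), draw disjoint small crosses, and disjoint arcs for the components of \(N\), and join up their ends generically in the complement. This creates further crossings, which we call {\em virtual}. Extend \(c\) to an area-preserving immersion \(C\) of a neighbourhood of the zero-section in \(T^*S^1\).

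A finite disjoint union of smooth closed discs in \(\CC\) can be carried to any other with the same areas by a compactly supported Hamiltonian diffeomorphism. By Lemma \ref{lma:thinfat} we can therefore find a smooth loop \(\phi_t\) of such diffeomorphisms with the following behaviour at each crossing \(c(\tau)=c(\tau')\). We take \(\phi_{\tau'}\) to be the identity, and:
\begin{itemize}
\item if \(\tau\) is a marked thin time with partner \(\tau'\), then \(\phi_\tau\) carries \(\Delta_\tau\) into the interior of \(\Delta_{\tau'}\);
\item if \(\tau\in I\) is marked with partner \(\tau'\), then \(\phi_\tau\) carries the disc bounded by the bubble into the interior of \(\Delta_{\tau'}\), and carries a disc containing the rest of \(K_\tau\) far away;
\item if the crossing is virtual, then \(\phi_\tau\) carries a disc containing \(K_\tau\) far away.
\end{itemize}
Here ``far away'' means off a large disc containing \(K_{\tau'}\). In every case
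\begin{equation}\label{eq:disjoint}
\phi_\tau(K_\tau)\cap\phi_{\tau'}(K_{\tau'})=\emptyset.
\end{equation}

Let \(V_t\) be the vector field generating \(\phi_t\), and let \(H_t\) be the compactly supported function with \(dH_t=-\iota_{V_t}(dx\wedge dy)\). For \(\rho\in[0,1]\) and small \(\delta>0\), define
\[\Psi_\rho(z,t,h)=\Big(\delta\phi_t(z),\ C\big(t,\ \delta^2(h+\rho H_t(\phi_t(z)))\big)\Big)\in\RR^2\times\RR^2.\]
On any compact subset of \(Q\) these are immersions once \(\delta\) is small, and \(\Psi_1\) multiplies the symplectic form by \(\delta^2\).

\begin{Lemma}\label{lma:genustwo}
For small \(\delta\) and suitable crossing signs, \(\Psi_1(W)\) is an embedded Lagrangian which is smoothly isotopic to \(\Sigma\#2P_+\).
\end{Lemma}
\begin{proof}
Apply Lemma \ref{lma:smoothW} to the set of all crossing times, using closed neighbourhoods of the \(K_\tau\) so small that the conditions on \(\phi_\tau\), including \eqref{eq:disjoint}, still hold for them. Let \(\mathcal K\subset Q\) be the compact set swept out by the isotopy.

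We claim that for small \(\delta\) every \(\Psi_\rho\) is injective on \(\mathcal K\). If not, take pairs of distinct points with equal images and let \(\delta\to0\). In the limit we get points \((z,t,h)\) and \((z',t',h')\) of \(\mathcal K\) with \(c(t)=c(t')\) and \(\phi_t(z)=\phi_{t'}(z')\). Moreover \(t\neq t'\), since \(C\) is locally injective. This contradicts \eqref{eq:disjoint}. Hence \(\Psi_1(W)\) is an embedded Lagrangian, and it is isotopic to \(\Psi_0(W')\).

To identify \(\Psi_0(W')\), consider the immersed solid torus
\[\bigcup_{t\in S^1}\delta\phi_t(D_t)\times\{c(t)\}.\]
Its parts over \(O_0,\ldots,O_n\) are disjoint embedded 3-balls \(B_0,\ldots,B_n\). Its part over \(E_i\) is a 1-handle from \(\partial B_i\) to \(\partial B_{i+1}\), compatible with orientations. The bubbles give one more handle, from \(\partial B_0\) to itself. By our choice of \(\phi_t\), these handles are disjoint and meet the spheres only at their feet.

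The cores of the handles cross the balls exactly at the marked times. At the time of a letter \(m_j^{\pm1}\), the core crosses \(B_j\) once, transversely. Reversing the sign of that crossing of \(c\) reverses the sign of this intersection. We can therefore choose the signs so that the cores spell \(w_0,\ldots,w_n,w_*\). The lemma follows from (H1), together with (H2) for the last handle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ribbon}]
Necessity follows from Remark \ref{rmk:known}(1) and (2), and the unknotted torus is represented by a product of circles.

Now suppose that \(\Sigma=\Sigma_0\#pP_+\#qP_-\) has \(e=-\chi>0\). Then \(r=p-q=e/2\) is positive. Use (H3) to replace \(q\) copies of \(P_+\#P_-\) by handles. Choose a set of handles joining the spheres in a tree, and orient the spheres compatibly with it. By (H2) we may assume that the other handles are compatible too. Thus \(\Sigma=\Sigma_1\#rP_+\), where \(\Sigma_1\) is an orientable ribbon surface of some genus \(g\). The equation \(e=-\chi\) reads \(2r=2g-2+r\), so \(r=2g-2\) and \(g\geq2\).

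Omit \(g-2\) of the handles outside the tree, leaving a ribbon surface \(\Sigma_2\) of genus \(2\). By Lemma \ref{lma:genustwo}, an ambient isotopy makes \(\Sigma_2\#2P_+\) Lagrangian. Tube this Lagrangian along the cores of the omitted handles. By Lemma \ref{lma:tubing}(1) and (H2), the result is isotopic to \(\Sigma_1\#(2g-2)P_+=\Sigma\).
\end{proof}

\section{Groups}

\subsection{Statement}

\begin{Theorem}\label{thm:groups}
A group is the group of a Lagrangian surface in \(\RR^4\) if and only if it is infinite cyclic or has a finite presentation
\[\big\langle m_1,\ldots,m_n\ \big|\ m_1^2=1,\quad m_{i(\ell)}=w_\ell\,m_{j(\ell)}\,w_\ell^{-1}\quad(\ell=1,\ldots,r)\big\rangle\]
in which the \(w_\ell\) are arbitrary words and the edges \(\{i(\ell),j(\ell)\}\) form a connected graph on \(\{1,\ldots,n\}\).
\end{Theorem}

\begin{Remark}
It follows that every finitely presented group which is normally generated by an involution has a central extension which is the group of a Lagrangian. Indeed, present it using finitely many conjugates \(m_i=w_im_1w_i^{-1}\) of the involution as generators. Keep these relations and \(m_1^2=1\), and replace each other relator \(R\) by the relations \(m_i=Rm_iR^{-1}\).
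\end{Remark}

\subsection{Neck-stretching}

The constraint in Theorem \ref{thm:groups} comes from the following lemma. Its proof uses the method of Viterbo and Eliashberg of stretching around a negatively curved Lagrangian; see \cite{CM}.

\begin{Lemma}\label{lma:involution}
The meridian of a nonorientable Lagrangian \(L\subset\RR^4\) satisfies \(m^2=1\).
\end{Lemma}
\begin{proof}
Embed a ball containing \(L\) in \(X=S^2\times S^2\), with factors of equal large area. This does not change the group of \(L\). By Remark \ref{rmk:known}(2), \(L\) has a metric of constant negative curvature. The closed Reeb orbits on its unit cotangent bundle are nondegenerate, and are noncontractible in \(T^*L\).

Fix \(x\in L\). For each compatible almost complex structure there is a holomorphic sphere through \(x\) in the class of a factor \cite{Gromov}. Stretch the neck around \(L\), using generic almost complex structures on \(T^*L\) and \(X\setminus L\). By SFT compactness \cite{BEHWZ}, these spheres have a limit building of genus zero with one marked point. Its components form a tree.

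Let \(n_v\) be the number of punctures and nodes on a component \(v\). If \(v\) lies in \(X\setminus L\), let \(\mu_v\) be the Maslov index of its compactification, a surface with boundary on \(L\). Otherwise put \(\mu_v=0\). Closed geodesics have Morse index zero, so a simple sphere with \(n\) punctures, in \(T^*L\) or \(X\setminus L\), has Fredholm index \(n-2+\mu\). (See \cite[Section 2]{CM}. Orientability plays no role: the unstable line field is flow-invariant and transverse to the vertical one, so the Conley--Zehnder index of an orbit equals the Maslov index of the vertical line field in any trivialisation.)

Put \(i_v=n_v-2+\mu_v\). The sum of \(n_v-2\) over a tree is \(-2\), and \(\sum\mu_v=2c_1=4\). Therefore
\[\textstyle\sum_vi_v=2.\]
Every \(i_v\) is nonnegative:
\begin{itemize}
\item If \(v\) is a \(d\)-fold cover of a simple curve in \(X\setminus L\) with \(n\) punctures and Maslov index \(\mu\), then genericity and the Riemann--Hurwitz formula give \(\mu_v=d\mu\geq d(2-n)\geq2-n_v\).
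\item A nonconstant component in \(T^*L\) or in the neck has at least two punctures, by exactness and because no orbit is contractible.
\item A constant component has \(n_v\geq2\) by stability.
\end{itemize}

Some nonconstant component \(v_0\) in \(T^*L\) passes through \(x\). By genericity its underlying simple curve has index at least \(2\), hence at least four punctures. So \(i_{v_0}\geq2\), and \(i_v=0\) for every other component. In particular, any leaf \(v\) of the tree has \(\mu_v=1\).

Modulo \(2\), the Maslov index is the value of \(w_1(L)\) on the boundary. So this leaf is a plane in \(X\setminus L\) asymptotic to an orientation-reversing geodesic. Its Reeb orbit is a loop in the normal circle bundle of \(L\) which conjugates \(m\) to \(m^{-1}\) and is contractible in \(X\setminus L\). Hence \(m=m^{-1}\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
The orientable Lagrangians are unknotted tori, with group \(\ZZ\). For any surface in \(\RR^4\), a generic height function presents its group with a meridian \(m_i\) for each minimum and a relation \(m_i=wm_j^{\pm1}w^{-1}\) for each saddle \cite{Kamada}. The associated graph is connected because the surface is. For a nonorientable Lagrangian, Lemma \ref{lma:involution} lets us add the relation \(m_1^2=1\) and then drop the signs.

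Conversely, given such a presentation, attach to an unlink of \(n\) spheres one oriented handle for each conjugation relation, and two trivial handles. This is a ribbon surface \(\Sigma\) of genus \(g\geq2\). The surface \(\Sigma\#(2g-2)P_+\) has the given group, and it is isotopic to a Lagrangian by Theorem \ref{thm:ribbon}.
\end{proof}

\section{Stable flexibility}

\subsection{Statement}

Let \((X,\omega)\) be any symplectic 4-manifold. For a surface \(\Sigma\subset X\), put
\[s\Sigma=\Sigma\#T\#P_+\#P_+.\]
A {\em stabilisation} of a Lagrangian \(L\) is a tubing along an arc in a Darboux ball which meets \(L\) in a flat disc. This is the genus-raising operation of \cite[Section 2.1]{Evans}. By Lemma \ref{lma:tubing} the result is smoothly isotopic to \(sL\). We will see that for \(n\geq2\) the \(n\)-fold stabilisation \(S^nL\) is well-defined up to Lagrangian isotopy.

\begin{Theorem}\label{thm:stable}
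\leavevmode
\begin{enumerate}
\item If \(\Sigma\subset X\) is any surface with \(e=-\chi\), then \(s^n\Sigma\) is smoothly isotopic to a Lagrangian for all large \(n\).
\item Let \(L_0,L_1\subset X\) be Lagrangians. If \(s^nL_0\) and \(s^nL_1\) are smoothly isotopic for some \(n\geq0\), then \(S^nL_0\) and \(S^nL_1\) are Lagrangian isotopic for all large \(n\).
\end{enumerate}
\end{Theorem}

\begin{Remark}
Stabilisation is needed in (1) because knotted tori in \(\RR^4\) are not Lagrangian, and in (2) because of Seidel's knotted spheres \cite{Seidel}. Part (1) is a closed counterpart of the approximation theorem in \cite{DR}. Part (2) is modelled on the theorem of Fuchs and Tabachnikov for Legendrian knots \cite{FT}, and on stable isotopy theorems for smooth surfaces \cite{BS}.
\end{Remark}

The nonsqueezing phenomena of \cite{Evans,AE} therefore disappear after stabilisation, whatever the knot type.

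\begin{Corollary}
Let \(\omega_\lambda\), \(\lambda\in[0,1]\), be a path of symplectic forms and let \(L\) be \(\omega_0\)-Lagrangian. For large \(n\), the smooth isotopy class of \(s^nL\) contains an \(\omega_\lambda\)-Lagrangian for every \(\lambda\).
\end{Corollary}
\begin{proof}
For \(n\geq1\) the set of \(\lambda\) for which this holds is open, by Moser's argument near the surface, because \(H^2(s^nL;\RR)=0\). These sets increase with \(n\), and they cover \([0,1]\) by Theorem \ref{thm:stable}(1).
\end{proof}

The proof of Theorem \ref{thm:stable} gives no bound on \(n\), and we have not settled the following.

\begin{Question}
For \(X=\RR^4\), is there a single \(n\) which works in Theorem \ref{thm:stable}(1) for every surface? For ribbon surfaces \(n=1\) works, by Theorem \ref{thm:ribbon}.
\end{Question}

\subsection{Independence of choices}

\begin{Lemma}\label{lma:welldefined}
For \(n\geq2\), any two \(n\)-fold stabilisations of \(L\) are Lagrangian isotopic.
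\end{Lemma}
\begin{proof}
Let \(L'\) be a stabilisation of \(L\). The arcs which can be used to stabilise \(L'\) are all isotopic, so only their framings matter. Drag one end of such an arc once around the loop of Lemma \ref{lma:tubing}(2), and then pull the arc back across the disc. This returns the arc to its starting position and changes its framing by \(\pm1\). Hence all stabilisations of \(L'\) are Lagrangian isotopic.

If \(L''\) is another stabilisation of \(L\), we may assume that the two are performed in disjoint balls. Performing both gives a common stabilisation of \(L'\) and \(L''\). The lemma follows by induction.
\end{proof}

Write \(R(f)\) for the surface obtained by resolving all double points of a generic immersion \(f\).

\begin{Lemma}\label{lma:rotate}
If \(f\) is a generic Lagrangian immersion of a nonorientable surface, then the Lagrangian isotopy class of \(R(f)\) does not depend on which version of the surgery is used at each double point.
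\end{Lemma}
\begin{proof}
Resolving the others first, we may assume there is only one double point. The curves \(\zeta_1\zeta_2=\epsilon\) are Lagrangian for all complex \(\epsilon\). Over an annulus in each branch they are graphs of closed 1-forms, depending real-linearly on \(\epsilon\).

The obstruction to extending these two forms to a closed form on the rest of the domain lies in \(H^2_c(\,\cdot\,;\RR)\) of a connected nonorientable surface, which vanishes. Choose the extension linearly in \(\epsilon\). Its graph in a Weinstein neighbourhood, glued to the curve \(\zeta_1\zeta_2=\epsilon\), is an embedded Lagrangian for all small \(\epsilon\neq0\). Now rotate \(\epsilon\) from the positive to the negative real axis.
\end{proof}

\subsection{Regular homotopies}

We use the Gromov--Lees theorem \cite{Lees,EM} in the following form. Let \(F\) be a closed nonorientable surface and \(U\) a symplectic 4-manifold. Then Lagrangian regular homotopy classes of Lagrangian immersions \(F\to U\) correspond bijectively to homotopy classes of pairs consisting of a map \(f\colon F\to U\) and a complex isomorphism \(TF\otimes\CC\cong f^*TU\). The usual condition \(f^*[\omega]=0\) is automatic.

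\begin{Lemma}\label{lma:common}
If generic immersions \(f_0,f_1\colon F\to U\) are regularly homotopic, then \(R(f_0)\) and \(R(f_1)\) become isotopic in \(U\) after finitely many tubings of each. This holds in both the smooth and the Lagrangian setting.
\end{Lemma}
\begin{proof}
A generic regular homotopy has only transverse double points, apart from finitely many tangencies at which a pair is born or dies. A smooth birth is a finger move \cite[Chapter 1]{FQ}.

At a Lagrangian birth, there are Weinstein coordinates on one sheet in which the other is the graph of \(d(\pm x_1^2+x_2^3-\tau x_2)\), where \(\tau\) is the parameter. After a linear symplectic change of \(z_1\), the sheets are
\[\{y_1=y_2=0\}\quad\mbox{and}\quad\{x_1=0,\ y_2=3x_2^2-\tau\}.\]
For \(\tau<0\), perform a finger move along the segment of the \(y_2\)-axis joining the sheets. Let \(\tau\) increase to a very small positive value, and then shrink the finger away. If \(\psi'\) is even, and decreasing in \(|x_2|\) where it is positive, then there are exactly two transverse intersections throughout. So this birth too is a finger move, up to deformation through generic Lagrangian immersions.

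By Lemma \ref{lma:rotate}, the isotopy classes of \(R(f_0)\) and \(R(f_1)\) are therefore related by a sequence of tubings and inverse tubings. Any two tubings of one surface can be performed along disjoint arcs, and then they commute. So an inverse tubing followed by a tubing can be replaced by a tubing followed by an inverse tubing. Repeat this until all the tubings come first.
\end{proof}

Now let \(\Sigma\subset X\) be nonorientable with \(e=-\chi\), and let \(U\) be a tubular neighbourhood of it. Call a surface in \(U\) {\em standard} if it is smoothly isotopic in \(U\) to \(s^n\Sigma\) for some \(n\geq0\).

The fundamental group of \(U\setminus s^n\Sigma\) is generated by loops in the normal circle bundle of \(s^n\Sigma\). This is clear for \(n=0\), and follows in general from van Kampen's theorem. So all arcs in \(U\) on a standard surface are homotopic. Consequently every tubing of a standard surface is standard, and every Lagrangian tubing of a standard Lagrangian is Lagrangian isotopic to a stabilisation.

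\begin{Lemma}\label{lma:exist}
There is a standard Lagrangian in \(U\).
\end{Lemma}
\begin{proof}
Since \(H^2(\Sigma;\ZZ)=\ZZ/2\), complex bundles of rank two on \(\Sigma\) are classified by \(w_2\). This equals \(\chi\) modulo \(2\) for \(T\Sigma\otimes\CC\), and \(e\) modulo \(2\) for \(TU|_\Sigma\). So these bundles are isomorphic, and the inclusion of \(\Sigma\) is homotopic to a generic Lagrangian immersion \(f\colon\Sigma\to U\).

By Hirsch--Smale theory, the only obstruction to deforming this homotopy to a regular homotopy is an integer, equal to half the difference of the normal Euler numbers. Both Euler numbers are \(-\chi\), so it vanishes. By Lemma \ref{lma:common}, some iterated smooth tubing of the Lagrangian \(R(f)\) is standard. By Lemma \ref{lma:tubing}(1), Lagrangian tubings along the same arcs give the same smooth isotopy class.
\end{proof}

\begin{Lemma}\label{lma:unique}
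Any two standard Lagrangians in \(U\) have iterated stabilisations which are Lagrangian isotopic.
\end{Lemma}
\begin{proof}
After stabilising one of them, they are the images of homotopic Lagrangian embeddings \(f_0,f_1\colon F\to U\). By Lemma \ref{lma:common}, it suffices to make these Lagrangian regularly homotopic by stabilising and reparametrising.

Since \(H^2(U;\ZZ)=\ZZ/2\), we can fix a trivialisation of the square of the canonical bundle of \(U\). This gives each \(f_i\) a Maslov class \(\mu_i\in H^1(F;\ZZ)\). Along a homotopy from \(f_0\) to \(f_1\), the two complexified differentials differ by an automorphism of \(TF\otimes\CC\). As \(SL_2(\CC)\) is 2-connected, this automorphism is determined up to homotopy by the class \(d\in H^1(F;\ZZ)\) of its determinant, and \(\mu_1-\mu_0=2d\). The group \(H^1(F;\ZZ)\) is torsion-free, so we only need to make the Maslov classes agree.

Stabilise both embeddings using the same local model at the same point of \(F\). We get embeddings \(f_i'\colon F'\to U\) homotopic to \(f_i\circ\pi\), where \(\pi\colon F'\to F\) collapses the new summand. Their Maslov classes differ by \(2\pi^*d\). By Lemma \ref{lma:tubing}(2), the summand contains an embedded loop \(w\) of Maslov index \(1\). This loop is one-sided, so it is the core of a M\"obius strip \(M\).

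Write \(d\) as a sum of classes \(d_\gamma\) dual to cooriented simple closed curves \(\gamma\subset F\) which avoid the stabilised disc. For each \(\gamma\), join a parallel copy of \(\gamma\) to \(\partial M\) by a band. The new curve and \(\gamma\) cobound an annulus containing the cross-cap \(M\). Let \(\varphi_\gamma\) be the diffeomorphism of \(F'\) which slides \(M\) once around this annulus. It is the product of opposite Dehn twists in the two boundary curves, whose homology classes differ by \(\pm2[w]\). So it acts on \(H_1(F';\ZZ)\) by
\[\xi\longmapsto \xi\pm2\,\langle\pi^*d_\gamma,\xi\rangle\,[w].\]
Thus reparametrising by \(\varphi_\gamma\) or its inverse adds \(2\pi^*d_\gamma\) to the Maslov class, and leaves its value on \(w\) unchanged.

Moreover \(\pi\circ\varphi_\gamma\) is homotopic to \(\pi\), because \(\varphi_\gamma\) becomes isotopic to the identity when \(M\) is collapsed to a point. Reparametrising \(f_0'\) in this way for each \(\gamma\), we obtain an embedding which is homotopic to \(f_1'\) and has the same Maslov class.
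\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Part (1) is Lemma \ref{lma:exist} applied to \(s\Sigma\), followed by further stabilisations.

For (2), we may stabilise first and assume that \(L_0\) and \(L_1\) are nonorientable and joined by a smooth isotopy \(\Sigma_\tau\). Choose \(0=\tau_0<\cdots<\tau_r=1\) and tubular neighbourhoods \(U_i\) of \(\Sigma_{\tau_i}\) such that \(U_i\) contains \(\Sigma_\tau\) for all \(\tau\in[\tau_{i-1},\tau_i]\). For \(0<i<r\), apply Lemma \ref{lma:exist} to a tubular neighbourhood of \(\Sigma_{\tau_i}\) inside \(U_i\cap U_{i+1}\), obtaining a Lagrangian \(\Lambda_i\). Put \(\Lambda_0=L_0\) and \(\Lambda_r=L_1\).

Both \(\Lambda_{i-1}\) and \(\Lambda_i\) are standard in \(U_i\), so Lemma \ref{lma:unique} applies to them. By Lemma \ref{lma:welldefined} we conclude that \(S^{n_0}L_0\) and \(S^{n_1}L_1\) are Lagrangian isotopic for some \(n_0,n_1\geq2\). Comparing Euler characteristics gives \(n_0=n_1\), and the isotopy persists under further stabilisation.
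\end{proof}

\end{document}
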